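\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\fp}{\operatorname{f.p.}\!\int}
\newcommand{\pf}{\par\medskip\noindent{\bf Proof}. }
\newcommand{\qed}{\hfill$\square$\par\medskip}
\begin{document}
\title{The quantum dilogarithm and the spectrum of\\ the quantized mirror curve of local $\PP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Fix $\hbar>0$ and put
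$$h=2\pi\hbar,\qquad q=e^{\pi i\hbar},\qquad q^\vee=e^{\pi i/\hbar},\qquad \sigma=\frac{\pi}{12}(\hbar+\hbar^{-1}).$$
We call $\hbar$ {\it generic} if it is irrational and $\log|\sin\pi k\hbar|=o(k)$. Then $1/\hbar$ is generic too. Every irrational number which is not a Liouville number is generic. Faddeev's quantum dilogarithm \cite{F}, normalized as in \cite{G}, is
$$\Phi(z)=\exp\Bigl(-\frac14\int_{\R+i0}\frac{e^{-ipz}}{\sh(\pi p)\sh(\pi\hbar p)}\frac{dp}{p}\Bigr).$$
We use the following standard facts.
\begin{itemize}
\item $\Phi$ is meromorphic, and unimodular on $\R$. Its zeros are at the points $\pi i(m+n\hbar)$ with $m,n$ odd and positive. Its poles are at the opposite points.
\item $\Phi(z+ih)=(1+qe^z)\Phi(z)$ and $\Phi(z)\Phi(-z)=e^{-iz^2/2h-i\sigma}$.
\item If $\hbar$ is generic and $\re z<0$, then $\Phi(z)=\Psi^q(e^z)\Psi^{q^\vee}(e^{z/\hbar})$, where
$$\Psi^q(X)=\exp\sum_{k\ge1}\varepsilon_kX^k,\qquad \varepsilon_k=\frac{(-1)^{k-1}}{k(q^k-q^{-k})}.$$
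\item $|\log\Phi(z)|\le K(1+|\im z|)e^{\re z/K}$ for $\re z\le-1$, with $K$ locally uniform in $\hbar$.
\end{itemize}

Let $x_1,x_2$ be a Heisenberg pair in $L^2(\R)$ with $[x_1,x_2]=ih$, and let $x_3=-x_1-x_2$. The quantized mirror curve of local $\PP^2$ is the operator
$$O=e^{x_1}+e^{x_2}+e^{x_3},$$
defined as a sum of quadratic forms. Its spectrum $\lambda_0\le\lambda_1\le\dots$ is discrete, and $\log\lambda_n$ grows like $\sqrt n$ \cite{KMZ,LST}. So $\Xi(\kappa)=\det(1+\kappa O^{-1})$ is an entire function.

Write $\CT$ for the constant term of a noncommutative Laurent polynomial. The {\it quantum mirror map}, in its two sign conventions, is
$$t(\lambda)=\log\lambda-\sum_{k\ge1}\frac{\CT(O^k)}{k\lambda^k},\qquad
\tau(\kappa)=\log\kappa-\sum_{k\ge1}\frac{\CT(O^k)}{k(-\kappa)^k}.$$
Only multiples of $3$ contribute to these sums.

Let $n_{g,d}$ be the Gopakumar--Vafa invariants of local $\PP^2$, defined by its Gromov--Witten theory. Let $M_d$ be the moduli space of stable one-dimensional sheaves on $\PP^2$ of degree $d$ and Euler characteristic $1$. Put $B_{d,m}=\dim H^{d^2+1+m}(M_d)$ and $\Omega_d(y)=(-1)^{d+1}\sum_mB_{d,m}y^m$. These polynomials are the Nekrasov--Shatashvili limit of the refined BPS invariants, see \cite{CKK,B2}. Set
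\begin{align*}
F^{\rm GW}(Q,g_s)&=\sum_{g,d,k}\frac{n_{g,d}}{k}\Bigl(2\sin\frac{kg_s}2\Bigr)^{2g-2}Q^{dk},\qquad
F^{\rm NS}(\tau,h)=\sum_{d,k}\frac{\Omega_d(q^k)\,e^{-3dk\tau}}{2k^2\sin(kh/2)},\\
J(\tau)&=\frac{3\tau^3}{4\pi h}+\Bigl(\frac{\pi}{2h}-\frac h{16\pi}\Bigr)\tau
+\frac1{2\pi}(\tau\partial_\tau+h\partial_h-1)F^{\rm NS}+F^{\rm GW}\Bigl(-e^{-3\tau/\hbar},\frac{2\pi}\hbar\Bigr).
\end{align*}

\begin{theorem}\label{A}
Let $\hbar$ be generic. There is a constant $A(\hbar)$ such that for all sufficiently large $|\kappa|$ the series converge and
\begin{equation}\label{TS}
\det(1+\kappa O^{-1})=\sum_{n\in\Z}\exp\bigl(A(\hbar)+J(\tau(\kappa)+2\pi in)\bigr).
\end{equation}
The threshold for $|\kappa|$ is locally uniform in $\hbar\in(0,\infty)$. For large positive $\kappa$ each term on the right extends continuously to all $\hbar>0$, and (\ref{TS}) holds for every $\hbar>0$.
\end{theorem}

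The spectrum itself is described by a product of quantum dilogarithms. Put
\begin{equation}\label{V}
V(t)=\frac{9t^2}{2h}-3\sigma+3i\sum_{d,m}(-1)^{d+1}d\,B_{d,m}\log\Phi\bigl(-3dt+\pi im(1+\hbar)\bigr).
\end{equation}

\begin{theorem}\label{B}
For every $\hbar>0$ and all sufficiently large $n$ one has $V(t(\lambda_n))=2\pi(n+\frac12)$.
\end{theorem}

Theorem \ref{A} is the topological string/spectral theory correspondence conjectured by Grassi, Hatsuda and Mari\~no \cite{GHM}, for its basic example. Their Planck constant is our $h$. The form of $J$, and the cancellation of its poles, were proposed in \cite{HMMO}. Theorem \ref{B} is the exact quantization condition conjectured by Wang, Zhang and Huang \cite{WZH}. For its form in terms of double sine functions see \cite{H}.

The earlier rigorous results include the kernel of $O^{-1}$ \cite{KMZ}, the Weyl law \cite{LST}, and consequences of the conjecture for $K_2$-regulators \cite{DKS}. Spectral equations for complex $\hbar$ were derived in \cite{KS}. The two conjectures were related to each other by formal identities in \cite{SWH,GG}. As far as we know, neither had been proved for any mirror curve at any real $\hbar$. We do not prove the closed formula for the constant $A(\hbar)$ proposed in \cite{GHM}, and we do not treat other toric threefolds.

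\medskip
In \cite{G} a quantized cluster surface was studied through its difference operators, their modular duals, and integral operators built from $\Phi$. That surface is of finite type, and the outcome is the pentagon relation. We apply the same viewpoint to the mirror of $\PP^2$. Here the pentagon relation is replaced by the infinite wall-crossing formula (\ref{wall}), and this formula determines the spectrum. The terms of (\ref{TS}) arise as follows:
\begin{center}
\begin{tabular}{rcl}
solutions of the difference equation&$\longleftrightarrow$&Betti numbers of $M_d$,\\
their $ih$-periodic ambiguity&$\longleftrightarrow$&Gromov--Witten invariants,\\
completeness of the eigenfunctions&$\longleftrightarrow$&the term $h\partial_hF^{\rm NS}$.
\end{tabular}
\end{center}
The formulas are exact because no semiclassical limit is taken. Instead we send the {\it argument} of an eigenfunction to $+i\infty$, where one branch of the curve dominates the others.

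\medskip
{\it Outline}. Section 2 contains the analysis. Its main result is the trace formula, Theorem \ref{main}. Section 3 identifies two power series from Section 2 with enumerative generating functions. It uses only Section 2.2 and the published theorems quoted there.

\section{The quantized mirror curve}

In Sections 2.1--2.5, $\hbar$ is generic and $z=x+iy$. The letter $K$ denotes positive constants which do not depend on the spectral parameter. The letter $C$ denotes constants which may depend on it and on the eigenfunction.

\subsection{The symmetry of order three}

Put $w=ih\,d/dz$ and realize $x_1=w-z/2$, $x_2=w+z/2$, $x_3=-2w$. Then
\begin{equation}\label{O}
Of(z)=P(z)f(z+ih)+f(z-2ih),\qquad P(z)=2\ch\frac{z+ih/2}2 .
\end{equation}
Let ${\cal W}$ be the span of the functions $z^ke^{-az^2+bz}$ with $\re a>0$, cf.\ \cite{G}. It is a core for the form of $O$. Indeed, Gaussian averages of the Weyl unitaries approximate the identity in the form norm, preserve ${\cal W}$, and map $L^2$ continuously to the form domain.

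The unitary operator
$$Sf(z')=\frac{e^{i\pi/12}}{\sqrt{6\pi h}}\int e^{-i(z^2+4zz'+z'^2)/12h}f(z)\,dz$$
satisfies $Sx_{i+1}=x_iS$ and fixes $\exp(-z^2/(4\sqrt3h))$. Hence it commutes with $O$, and $S^3=1$. Put $e_\pm(s)=e^{\pm iz^2/4h-isz/h}$. Integrating along a path from the third quadrant to the first, we get
\begin{equation}\label{gauss}
Se_+(s)=e^{i\pi/3-3is^2/2h}\,e_-(s).
\end{equation}
The function $\phi(z)=e^{-i\sigma/2-iz^2/4h}/\Phi(z)$ satisfies $P(z)\phi(z+ih)=\phi(z)$ and $\phi(z)\phi(-z)=1$. For $\pm x>0$ we have
\begin{equation}\label{phi}
\phi(z)=e^{\pm i\sigma/2\pm iz^2/4h}\bigl(\Psi^q(e^{\mp z})\Psi^{q^\vee}(e^{\mp z/\hbar})\bigr)^{\pm1}.
\end{equation}

The following picture is a useful guide. Let $T$ be the triangle $\{x_i\le1\}$ in the classical phase plane. For large $t$ the curve $O=e^t$ is close to the boundary of $tT$. One corner lies over $z=0$. The adjacent sides lie over $0<\pm z<3t$ and carry the waves $e_\pm(t)$. The operator $S$ rotates the triangle.

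\subsection{Local solutions}

As in \cite{ACDKV}, we start from a Riccati equation:
$$r(z)=1-\frac{P(z-ih)P(z-2ih)}{\lambda^3\,r(z-ih)\,r(z-2ih)}.$$
The numerator is $2\ch(z-ih)+q+q^{-1}$. In the region $2\ch x+2<|\lambda|^3/32$ the right side is a contraction of the set $|r-1|\le\frac12$. So there is a unique solution in this set, and it is holomorphic in $e^z$ and $\lambda^{-3}$. With $Y=e^w$, multiplying out gives
\begin{equation}\label{fact}
\lambda-O=\lambda\Bigl(r(z)-\frac{P(z-2ih)}{\lambda^2r(z-2ih)}Y^{-1}-\frac1\lambda Y^{-2}\Bigr)(1-{\cal N}),\qquad {\cal N}=\frac{P(z)}{\lambda r(z)}Y .
\end{equation}
Write $\log r=\sum r_ne^{nz}$. Since $\CT$ is a trace, $\CT\log$ is additive on power series in $1/\lambda$. So (\ref{fact}) gives $r_0=\CT\log(1-O/\lambda)=t(\lambda)-\log\lambda$. Let $\lambda(t)$ be the function inverse to $t(\lambda)$. Put $Q=e^{-3t}$ and
$$u(X)=\exp\sum_{n\ne0}\frac{r_nX^n}{q^{2n}-1}.$$
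Since $\hbar$ is generic, $u$ is holomorphic in $(X,Q)$ when $|Q|(|X|+|X|^{-1})<1/K$. It equals $1$ at $Q=0$. The coefficient of $Q^k$ is a Laurent polynomial in $X$ of degree at most $k$, rational in $q$. For real $t$, uniqueness gives $\overline{r(-\bar z)}=r(z)$, whence $\overline{u(\bar X)}=u(1/X)$. The function $\phi(z)e^{-itz/h}u(e^z)$ is fixed by ${\cal N}$, so it solves $Of=\lambda(t)f$.

For $c(X)$ holomorphic on $\frac12\le|X|\le2$, define Laurent coefficients by
$$c(X)/\Psi^q(X)=\sum a_n(c)X^n\quad(|X|<1),\qquad c(X)\Psi^q(1/X)=\sum b_n(c)X^n\quad(|X|>1).$$
Computing a constant term inside and outside the unit circle, we get
\begin{equation}\label{pair}
\CT\,c(X)c'(1/X)=\sum a_n(c)b_n(c')=\sum b_n(c)a_n(c').
\end{equation}
Put $a_n=a_n(u)$, $b_n=b_n(u)$, $D_n=Q^{-n}q^{3n^2}$ and $u(X)u(1/X)=\sum\rho_nX^n$.

\begin{lemma}\label{zeta}
(i) There is a function $\zeta(Q;q)=1+O(Q)$, holomorphic near $Q=0$, such that $D_nb_n=\zeta a_n$ for all $n$.

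(ii) Let $Q$ be small and $|\eta|=1$. If $c\neq0$ and $D_nb_n(c)=\eta a_n(c)$ for all $n$, then $\eta=\zeta$ and $c$ is a multiple of $u$.

(iii) As power series in $Q$,
$$\rho_0\,\partial_t\log\zeta=3\sum na_nb_n,\qquad
\rho_0\,\partial_h\log\zeta=\frac{3i}2\sum n^2a_nb_n+2\sum_{n>0}\rho_n\partial_h\varepsilon_n .$$
\end{lemma}

\pf (i) By (\ref{phi}), the series $\sum a_ne_-(t+ihn)$ and $\sum b_ne_+(t+ihn)$ solve $Of=\lambda f$. With $\ell=\lambda e^{-t}=1+O(Q)$, this means
\begin{align*}
(q^{2n}-\ell)a_n+q^{2n-1}a_{n-1}+Qq^{-4n-2}a_{n+1}&=0,\\
(q^{2n}-\ell)b_n+q^{2n+1}b_{n+1}+Qq^{-4n+2}b_{n-1}&=0.
\end{align*}
So the sequence $D_nb_n\in\C[[Q]]$ solves the first recursion. A solution of that recursion modulo $Q$ vanishes if its term with $n=0$ does. Hence the same holds over $\C[[Q]]$, and we may take $\zeta=b_0/a_0$.

(ii) Let $\|c\|$ be the supremum on the annulus. We have $|a_n(c)|\le K2^n\|c\|$ and $|b_n(c)|\le K2^{-n}\|c\|$. The equation then bounds $|b_n(c)|$ and $|a_{-n}(c)|$, for $n\ge1$, by $K(2|Q|)^n\|c\|$. These coefficients determine the nonconstant part of $c$ by triangular formulas, so $\|c-\CT c\|\le K|Q|\,\|c\|$. Thus the solutions form a line, and $\CT\,c(X)u(1/X)\ne0$. By (\ref{pair}), $\sum D_nb_n(c)b_n$ equals both $\eta$ and $\zeta$ times this number.

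(iii) Apply a derivation $\delta$ to (i), multiply by $a_n/D_n=b_n/\zeta$, and sum over $n$. This gives
$$\rho_0\,\delta\log\zeta=\sum a_nb_n\,\delta\log D_n+\sum(a_n\delta b_n-b_n\delta a_n).$$
In the last sum the terms with $\delta u$ cancel by (\ref{pair}). What remains is $2\sum_{n>0}\rho_n\delta\varepsilon_n$. \qed

We mark by $\vee$ the objects obtained by replacing $(Q,q)$ with $(Q^\vee,q^\vee)$, where $Q^\vee=e^{-3t/\hbar}$. Proposition \ref{NS} below computes $\zeta$. It shows that the function (\ref{V}) is
\begin{equation}\label{V2}
V(t)=\frac{9t^2}{2h}-3\sigma+3i\log\zeta+3i\log\zeta^\vee ,
\end{equation}
and that $|\zeta|=|\zeta^\vee|=1$ for real $t$. For large $\re t$ we have $\re V'>0$, so the zeros of $1+e^{iV(t)}$ are real and simple. We call them {\it roots}.

The {\it local solution} is
$$\psi_t(z)=\phi(z)e^{-itz/h}U(z),\qquad U(z)=u(e^z)u^\vee(e^{z/\hbar}),\qquad |x|\le2\re t .$$
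For $p=n+m/\hbar$ put $a_p=a_na^\vee_m$ and $b_p=b_nb_m^\vee$. Then $\psi_t$ equals $e^{-i\sigma/2}\sum a_pe_-(t+ihp)$ for $x<0$, and $e^{i\sigma/2}\sum b_pe_+(t+ihp)$ for $x>0$. For real $t$ we have $\overline{\psi_t(\bar z)}=\psi_t(-z)$.

\subsection{Eigenfunctions near $+i\infty$}

\begin{proposition}\label{top}
Let $t$ be large, and let $\psi\in L^2(\R)$ satisfy $O\psi=\lambda(t)\psi$ and $S\psi=\omega\psi$. Then $\psi=\gamma\psi_t+\psi'$, where $\gamma\in\C$, and $\psi'$ is holomorphic in the half-strip $|x|\le2t$, $y\ge0$, with
\begin{equation}\label{rem}
|\psi'(z)|\le C(Ke^{-t/2})^{y/h}.
\end{equation}
If $\gamma\ne0$, then $\omega=e^{i\sigma+i\pi/3-3it^2/2h}\zeta\zeta^\vee$. In particular $t$ is then a root.
\end{proposition}

\pf We first need bounds valid for every eigenfunction.

\begin{lemma}\label{cont}
An eigenfunction $\psi$ of $O$ extends to a meromorphic solution of $O\psi=\lambda\psi$, with poles only on the half-line $x=0$, $y\ge h/2$. For $-5h/2\le y\le h/2$ the functions $e^{(1+y/h)|x|/6}\psi(x+iy)$ are bounded in $L^2(dx)$. For $|x|\ge2$ and $y\ge0$,
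\begin{equation}\label{growth}
|\psi(z)|\le Ce^{-|x|/6}\bigl(K\max(\lambda e^{-|x|/2},e^{-|x|/6})\bigr)^{y/h}.
\end{equation}
\end{lemma}

\noindent{\it Proof of Lemma \ref{cont}}. Since $\psi$ lies in the domains of the $e^{x_i/2}$, it is holomorphic for $-h<y<h/2$. Its boundary values $\psi(x-ih)$ and $e^{|x|/4}\psi(x+ih/2)$ are in $L^2$. Testing the equation against ${\cal W}$ and shifting contours, we get for all $G\in{\cal W}$
$$\int_{y=h}G(z)\psi(z-2ih)\,dz=\int_{y=-h/2}G(z)\bigl(\lambda\psi(z)-P(z)\psi(z+ih)\bigr)dz .$$
Take $G=e^{-z^2+i\xi z}$ with $\xi\in\R$. By the Paley--Wiener theorem, the two integrands at $\xi=0$ are the boundary values of one Hardy function on the strip between the two lines. This continues $\psi$ down to $y=-5h/2$. There $e^{-|x|/4}\psi\in L^2$, and the equation holds on the line $y=-h/2$.

The three lines theorem, applied to $\psi(z)\exp\bigl((\frac16-\frac{iz}{12h})\sqrt{z^2+9h^2}\bigr)$, gives the $L^2$ bounds. The equation and Morera's theorem now continue $\psi$ in both directions. Poles can come only from zeros of $P$.

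Finally, $|P|\ge e^{|x|/2}/2$ for $|x|\ge1$. So the recursion $\psi(z+ih)=(\lambda\psi(z)-\psi(z-2ih))/P(z)$ propagates (\ref{growth}) upwards in the $L^2(dx)$ sense. Subharmonicity turns this into a pointwise bound. \qed

{\it The dominant part}. By (\ref{fact}), the function $\xi=(1-{\cal N})\psi$ satisfies
$$r(z)\xi(z)=\frac{P(z-2ih)}{\lambda^2r(z-2ih)}\xi(z-ih)+\frac1\lambda\xi(z-2ih).$$
In the strip $|x|\le2t$ the coefficients are holomorphic and $|P|\le2e^t$. Since $\xi$ is holomorphic for $y<-h/2$, it is holomorphic in the whole strip, and it obeys (\ref{rem}). The coefficient of ${\cal N}$ is bounded by $K$. So $\psi'=\sum_{k\ge0}{\cal N}^k\xi$ converges, is holomorphic, and obeys (\ref{rem}).

The difference $\psi-\psi'$ is fixed by ${\cal N}$. Therefore
$$\psi-\psi'=\phi(z)e^{-itz/h}u(e^z)\,c(e^{z/\hbar})$$
for some function $c$. It is holomorphic on the annulus $|\log|X||\le2t/\hbar$, since $\psi/\phi$ is holomorphic on the strip $-\pi-h/2<y<h/2$, whose width exceeds $h$. We may assume $c\neq0$.

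{\it The action of $S$}. Put $f=e^{-iz^2/4h}\psi$ and $z'=x'+iy'$. Up to a constant factor,
\begin{equation}\label{SI}
e^{iz'^2/4h}S\psi(z')=\int e^{i(z-z')^2/6h}f(z)\,dz .
\end{equation}
The kernel has modulus $e^{-(x-x')(y-y')/3h}$. Let $z'$ be real, with $|x'+3t/2|<1$. By (\ref{growth}), in the quadrant $x\ge2t$, $y\ge0$ the integrand is at most $Ce^{-x/6}e^{(K-t/6)y/h}$. So we can turn the part $[2t,\infty)$ of the contour into the vertical ray above $2t$. The resulting formula continues analytically to $y'>0$.

Now take $x'=-3t/2$, let $y'\to+\infty$, and deform the contour into
$$(-\infty,t]\cup[t,t+iy']\cup[t+iy',2t+iy']\cup[2t+iy',2t+i\infty).$$
The first piece contributes $O(e^{5ty'/6h})$. On the other pieces the part of $f$ coming from $\psi'$ is at most $C(Ke^{t/2})^{y/h}$, so it contributes $o(e^{ty'/h})$. The remaining part of $f$ is an absolutely convergent series in $e^{-i(t+ihp)z/h}$, of size $O(e^{ty/h})$. For this part we may prolong the second piece down to $t-i\infty$, with an error $O(e^{5ty'/6h})$. Then we integrate termwise using (\ref{gauss}). For $s=t+ih(n+m/\hbar)$ we have
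$$e^{-3is^2/2h}=e^{-3it^2/2h}D_nD^\vee_m ,$$
because the cross term is $e^{6\pi inm}=1$.

Compare the result with $\omega\psi(z')$. After division by $e_-(t)$ we get two almost periodic series in $y'$ whose difference tends to zero. The frequencies $n+m/\hbar$ are distinct, so the coefficients agree:
$$e^{i\sigma+i\pi/3-3it^2/2h}\,D_nb_n\,D_m^\vee b^\vee_m(c)=\omega\,a_n\,a^\vee_m(c).$$
Apply Lemma \ref{zeta}(i) to the index $n$, and Lemma \ref{zeta}(ii) to the index $m$. We get $c=\gamma u^\vee$ and the formula for $\omega$. The condition $\omega^3=1$ reads $e^{-iV(t)}=-1$. \qed

\subsection{Matrix coefficients}

Let $v=\alpha x_1+\beta x_2=sw+\nu z$ be a complex linear form on the phase plane. Its values at the corners of $T$ are
$$s_1=\beta-2\alpha,\qquad s_2=\alpha-2\beta,\qquad s_3=s=\alpha+\beta .$$
The rotation $x_i\mapsto x_{i+1}$ permutes them cyclically. The triangle $\Delta=\{s_i\le1\}$ in the space of real $v$ has vertices $x_1,x_2,x_3$.

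Consider the imaginary $v$ such that $|s_i|<1$ and all the numbers $s_i$, $s_i-s_j$ $(i\ne j)$ are nonzero. A {\it chamber} is a connected component of this set. Below, the imaginary part of $v$ lies in a chamber unless we say otherwise.

Put $a=ihs/2$ and define
\begin{equation}\label{corner}
e^{ts}f(t,v)=\fp\psi_t(a+z)\psi_t(a-z)e^{\nu z}dz .
\end{equation}
The contour goes from left to right, below the poles of the first factor and above those of the second. These poles lie on two different vertical lines. To the right of both lines the integrand is a convergent series in the exponentials $e^{(p-\alpha)z}$, with $p\in\Z+\Z/\hbar$. To the left it is a series in $e^{(p+\beta)z}$. The {\it finite part} is defined by ending the contour in these two regions and using termwise primitives for the tails. It does not depend on the endpoints.

The function $f$ is holomorphic in $v$ and in $(Q,Q^\vee)$, on a bidisc which does not depend on $v$. Put
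$$E(s)=\sum_pa_pb_pe^{ihps},\qquad I(t,v)=\frac1{hE(0)}\sum_{\rm rot}e^{ts}f(t,v).$$
The last sum is over the three rotations of $v$. At $Q=Q^\vee=0$ we have $E\equiv1$.

\begin{lemma}\label{I}
(i) For both signs, $F=I(t,\cdot)$ satisfies
\begin{equation}\label{rec}
\sum_{j=1}^3e^{\pm[v,x_j]/2}F(v+x_j)=\lambda(t)F(v).
\end{equation}

(ii) For imaginary $v$ with $|s_i|<1$ there is a smooth function $H(v)$, holomorphic in $(Q,Q^\vee)$, such that
\begin{equation}\label{dd}
hE(0)\,I(t,v)=9\,[s_1,s_2,s_3]\bigl(se^{ts}E(s)\bigr)+\sum_{\rm rot}se^{ts}H(v).
\end{equation}
The bracket denotes the second divided difference. Moreover $I(t,0)=V'(t)$.

(iii) At $Q^\vee=0$ one has $\frac92E''(0)+3H(0)=hE(0)\,(-3\sigma+3ih\,\partial_h\log\zeta)$.
\end{lemma}

\pf (i) After a translation, (\ref{corner}) becomes the finite part of $\int\psi_t(-z)(e^v\psi_t)(z)dz$. Use $O\psi_t=\lambda\psi_t$ and $e^ve^{x_j}=e^{[v,x_j]/2}e^{v+x_j}$. This gives one sign. The symmetry $\nu\mapsto-\nu$ of (\ref{corner}) gives the other. The equations are invariant under rotations.

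(ii) The terms $p=0$ of the two tails produce the poles $E(s)/\alpha$ and $E(s)/\beta$. The other denominators are at least $|p|$ in modulus, since $\alpha$ and $\beta$ are imaginary. As $\hbar$ is generic, the remaining terms sum to a smooth function.

At $s=0$ the factors $\phi$ cancel. The integrand is then a single exponential series on the whole strip, so its finite part is zero. Hence
$$f=s\Bigl(\frac{E(s)}{\alpha\beta}+H(v)\Bigr)$$
with $H$ smooth. Since $9\alpha\beta=(s_3-s_1)(s_3-s_2)$, we get (\ref{dd}). At $v=0$ it gives $I=9(t+E'(0)/E(0))/h$. This equals $V'(t)$ by (\ref{V2}) and Lemma \ref{zeta}(iii).

(iii) Differentiate $f$ in $s$ at $s=0$, with $\nu$ fixed. The terms in which $U$ is differentiated again have zero finite part. Therefore
$$-\frac{\rho_0}{\nu^2}+H(\nu z)=\sum_n\rho_nL(\nu+n),\qquad L(\nu)=\fp ih(\log\phi)'(z)e^{\nu z}dz .$$
The Gaussian factor of $\phi$ contributes nothing to $L$. Fourier inversion in the integral defining $\Phi$ gives
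$$L(\nu)=-\frac{\pi^2\hbar}{\sin\pi\nu\,\sin\pi\hbar\nu}.$$
The constant term of $L$ at $\nu=0$ is $-h\sigma$. At $\nu=\pm n$, for $n>0$, the residues are opposite and the constant term is $ih^2\partial_h\varepsilon_n$. Since $\rho_n=\rho_{-n}$,
$$H(0)=-h\sigma\rho_0+2ih^2\sum_{n>0}\rho_n\partial_h\varepsilon_n .$$
Also $E(0)=\rho_0$ and $E''(0)=-h^2\sum n^2a_nb_n$. Now use Lemma \ref{zeta}(iii). \qed

For an eigenfunction $\psi$ and imaginary $v$ put $m(v)=\langle\psi,e^v\psi\rangle$. With $\psi^*(z)=\overline{\psi(\bar z)}$ we have
\begin{equation}\label{m}
m(v)=\int\psi(z+a)\psi^*(z-a)e^{\nu z}dz .
\end{equation}
By Lemma \ref{cont}, this is holomorphic when $\re v$ is in the interior of $\Delta$. For imaginary $v$, the spectral theorem for $x_j$ shows that $m(v+\theta x_j)$ is continuous up to $\theta=1$. The eigenvalue equation in its weak form then gives (\ref{rec}) for $m$ at imaginary $v$.

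\begin{proposition}\label{mom}
In the setting of Proposition \ref{top}, $m(v)=|\gamma|^2hE(0)\,I(t,v)$ for all imaginary $v$ with $|s_i|<1$.
\end{proposition}

\pf Fix a small closed ball in each chamber, and let the imaginary part of $v$ lie in it. By analyticity and continuity it suffices to treat such $v$. The constants $K$ may depend on the balls. Let ${\cal R}$ be the set of $v$ for which the two smallest of the numbers $\re s_i$ differ by less than $3$. It is a neighborhood of three rays. On it, these two smallest numbers are less than $1$.

{\it Continuation}. By (\ref{growth}), the integral (\ref{m}) converges when $\re s\ge0$ and $\re s_1,\re s_2<1$. Here the contour separates the poles as in (\ref{corner}). Since $S\psi=\omega\psi$, the function $m$ is invariant under rotations. So it extends to the region where two of the $\re s_i$ are less than $1$, and in particular to ${\cal R}$. Put $F=m-|\gamma|^2hE(0)I$.

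{\it Growth}. We claim that on ${\cal R}$
\begin{equation}\label{Fb}
|F(v)|\le C(Ke^{t/2})^{\max\re s_i}
\end{equation}
outside a bounded set. By symmetry we may assume that $\re s\to+\infty$. Then $|\re\nu|<\frac12$.

Choose the contour in (\ref{corner}) with bounded real part. Let it cross the two lines of poles at the points $z=\mp a$, and let it stay away from them elsewhere. On this contour the factors $\phi$ are at most $K^{1+|\re v|}$, by (\ref{phi}) and the difference equation. So $|f(t,v)|\le K^{1+|\re v|}$ for all $\re v$. Hence the two rotated terms of $I$ are $O(K^{\re s})$.

It remains to compare (\ref{m}) with $|\gamma|^2$ times (\ref{corner}). End both contours at $x=\pm t$. The tails of (\ref{m}) satisfy (\ref{Fb}) by (\ref{growth}). The tails of (\ref{corner}) satisfy it by their series expansions.

Between $x=-t$ and $x=t$ substitute $\psi=\gamma\psi_t+\psi'$. The main terms cancel. In the term $\psi'(z+a)\psi_t(a-z)$ only the second factor has poles. So we can take a contour with $0\le y\le\im a$ which crosses their line at $z=a$. On it, $\psi_t$ is evaluated at heights at most $h\re s/2$, and $\psi'$ at heights at least $h\re s/2$. By (\ref{rem}) this term is $O((Ke^{t/4})^{\re s})$. The other cross term is symmetric to it, and the term with two factors $\psi'$ is smaller. This proves (\ref{Fb}).

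{\it A maximum principle}. For large $\re s$, shifting the contour in (\ref{m}) gives both equations (\ref{rec}) for $m$, hence for $F$. Put $\theta_j=[v,x_j]/2i=h(s_{j+1}-s_{j+2})/6$. Eliminating $F(v+x_1)$, we get
$$\sin(\theta_2-\theta_1)F(v+x_2)+\sin(\theta_3-\theta_1)F(v+x_3)=-\lambda\sin\theta_1\,F(v).$$
Let ${\cal R}_1\subset{\cal R}$ be the connected set where $\re s_1$ is strictly the smallest. Adding $x_j$ lowers $s_j$ by $2$ and raises the other two by $1$. It follows that $v+x_2$ and $v+x_3$ lie in ${\cal R}$ for $v\in{\cal R}_1$. So the last relation continues analytically to ${\cal R}_1$. Since $\im\theta_1$ stays away from zero,
$$|F(v)|\le K\lambda^{-1}\max\bigl(|F(v+x_2)|,|F(v+x_3)|\bigr).$$
The rotated inequalities hold on the rest of ${\cal R}$, away from ties.

Take a coset of $\Z x_1+\Z x_2$ on which there are no ties. Let $M$ be the supremum, over its points in ${\cal R}$, of $|F|$ divided by $(Ke^{t/2})^{\max\re s_i}$. By (\ref{Fb}), $M$ is finite. Each step $v\mapsto v+x_j$ raises $\max\re s_i$ by at most $1$. Therefore $M\le K\lambda^{-1}e^{t/2}M$. For large $t$ this forces $M=0$. Such cosets are dense, so $F=0$. \qed

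Let $m_n(v)$ be the matrix coefficients of an orthonormal basis of joint eigenfunctions of $O$ and $S$.

\begin{corollary}\label{cor}
For large $n$ the eigenvalue $\lambda_n$ is simple, $t_n=t(\lambda_n)$ is a root, and $m_n(v)=I(t_n,v)/V'(t_n)$.
\end{corollary}

\pf At $v=0$ the proposition gives $\|\psi\|^2=|\gamma|^2hE(0)V'(t)$. So $\gamma\ne0$ whenever $\psi\neq0$. By Proposition \ref{top}, $t$ is a root and it determines $\omega$. The linear form $\gamma$ is then injective on the eigenspace. \qed

\subsection{The main result}

Let $G(t)$ be holomorphic for large $\re t$, with a chosen primitive $\widetilde G$ and at most exponential growth in $\im t$ at a bounded rate. For a large real $t_0$ which is not a root, put
$$\Sigma_{t_0}[G]=\frac1{2\pi}\Bigl(\widetilde G(t_0)+\int_{t_0}^{t_0+i\infty}\frac{G\,dt}{1+e^{-iV}}+\int_{t_0}^{t_0-i\infty}\frac{G\,dt}{1+e^{iV}}\Bigr).$$
The two denominators grow like $e^{9t_0|\im t|/h}$, so the integrals converge. The derivative of $\Sigma_{t_0}[G]$ in $t_0$ is zero. When $t_0$ passes a root $t$, the residue theorem gives a jump $G(t)/V'(t)$.

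The {\it constant term} of a series $\sum_kp_k(t)e^{kt}$, with polynomial coefficients $p_k$ and real exponents $k$, is $p_0(0)$.

\begin{theorem}\label{main}
Every large root is of the form $t(\lambda_n)$. For every polynomial $g$ and large $t_0$,
\begin{equation}\label{trace}
\sum_{\lambda_n<\lambda(t_0)}g(\lambda_n)=\Sigma_{t_0}\bigl[g(\lambda(t))V'(t)\bigr].
\end{equation}
Here the primitive is the one with the same constant term as $g(\lambda(t))\,(-3\sigma+3ih\,\partial_h\log\zeta)$.
\end{theorem}

\pf Let $\vartheta$ be a Schwartz function on the phase plane. Write $\vartheta=\int\widehat\vartheta(v)e^vdv$, the integral being over imaginary $v$, and put $(F,\vartheta)=\int F\widehat\vartheta\,dv$. The Weyl quantization of $\vartheta$ is of trace class. Computing its trace in the basis of eigenfunctions gives
\begin{equation}\label{compl}
\sum_n(m_n,\vartheta)=\frac1{2\pi h}\int\vartheta\,dx_1dx_2 .
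\end{equation}

{\it No roots are missing}. Take $\vartheta\ge0$ with $\vartheta(0)=1$ and with $\widehat\vartheta$ supported near $0$. For $R\ge1$ let $\vartheta_R=\vartheta(\cdot/R)$. The Hermite--Genocchi formula says that $9[s_1,s_2,s_3]e^{ts}=\int_{tT}e^v$. In (\ref{dd}), replace $E$ and $H$ by their values at $Q=Q^\vee=0$. We get
$$(I(t,\cdot),\vartheta_R)=\frac1h\frac d{dt}\int_{tT}\vartheta_R+O\bigl(R^{-1}(1+t/R)^{-2}\bigr)+O(t^2e^{-t/K}),$$
uniformly in $R$. The middle term bounds the terms with $H$. To see this, rescale $v$ by $R$ and integrate by parts twice.

Consecutive roots are about $2\pi/V'$ apart. So the error terms, divided by $V'$ and summed over any set of large roots, are $O(1)$. Let $\mu_R(t)\ge0$ be the main term divided by $V'(t)$. It is $9t/(hV'(t))$ times an average of $\vartheta$ over the boundary of $(t/R)T$. Its total variation is therefore bounded uniformly in $R$. Comparing a sum with an integral, we find
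$$\sum_{\text{large roots}}\mu_R(t)=\frac1{2\pi h}\int\vartheta_R+O(1).$$
By (\ref{compl}) and Corollary \ref{cor}, the same formula holds for the sum over the roots $t_n$ alone. So the sum of $\mu_R$ over the missing roots is bounded as $R\to\infty$. Each of its terms is nonnegative and tends to a number greater than $\frac12$. Hence only finitely many roots are missing.

{\it The identity for $v$ in a chamber}. The function $\lambda(t)^kI(t,v)$ is a convergent series in the exponentials $e^{(s_i+k-3n-3m/\hbar)t}$ with $n,m\ge0$. None of the exponents is real, so it has a canonical termwise primitive. Using this primitive, put
$$\delta_k(v)=\sum_{\lambda_n<\lambda(t_0)}\lambda_n^km_n(v)-\Sigma_{t_0}\bigl[\lambda(t)^kI(t,v)\bigr].$$
By Corollary \ref{cor} and the previous step, the jumps cancel. So $\delta_k$ does not depend on $t_0$.

Let $\widehat\vartheta$ be smooth with compact support in the chamber. Let $t_0\to\infty$ along the points where $e^{iV(t_0)}=1$. On the vertical lines through these points,
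\begin{equation}\label{den}
|1+e^{\mp iV(t_0\pm iy)}|\ge K^{-1}e^{t_0y/K}\qquad(y\ge0).
\end{equation}
Each of the three terms of $I$, and of its primitive, contains the oscillating factor $e^{t_0s_i}$. Integration by parts in $v$ therefore gives $(\Sigma_{t_0}[I],\vartheta)\to0$. Since $\int\vartheta=0$, formula (\ref{compl}) shows that $(\delta_0,\vartheta)=0$. Thus $\delta_0=0$ on the chamber.

Suppose that $\delta_k=0$ on the chamber. By analyticity it vanishes whenever $\re v$ is inside $\Delta$. By continuity it vanishes at the points $v+x_j$, with $v$ in the chamber. Then (\ref{rec}) gives
$$\delta_{k+1}(v)=\sum_je^{[v,x_j]/2}\delta_k(v+x_j)=0 .$$
So all the $\delta_k$ vanish on the chamber.

{\it The limit $v\to0$}. Expand
$$\frac{g(\lambda(t))E(s)}{hE(0)}=\sum_kE_k(s)e^{kt},\qquad \frac{g(\lambda(t))H(v)}{hE(0)}=\sum_kH_k(v)e^{kt}.$$
The exponents $k$ run over a discrete subset of $\R$. By (\ref{dd}), the termwise primitive of $g(\lambda(t))I(t,v)$ is
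$$\sum_k\Bigl(9\,[s_1,s_2,s_3]\frac{se^{(s+k)t}E_k(s)}{s+k}+\sum_{\rm rot}\frac{se^{(s+k)t}H_k(v)}{s+k}\Bigr).$$
As $v\to0$ in the chamber, it tends to a primitive of $g(\lambda(t))V'(t)$. The constant term of the limit is $\frac92E_0''(0)+3H_0(0)$. Since $\hbar$ is irrational, positive powers of $Q^\vee$ do not contribute to the exponent $k=0$. So Lemma \ref{I}(iii) identifies this constant term with the one in the theorem. The vertical integrals pass to the limit by (\ref{dd}), and we obtain (\ref{trace}). \qed

\subsection{Proof of Theorems \ref{A} and \ref{B}}

{\bf Generic $\hbar$.} Take $g=1$ in (\ref{trace}), and choose $t_0$ with $V(t_0)=2\pi N$, $N\in\Z$. The primitive is $V$, and the two vertical integrals cancel. So exactly $N$ eigenvalues lie below $\lambda(t_0)$. This proves Theorem \ref{B}.

Let $\Gamma(Q;q)$ be the power series without constant term such that
\begin{equation}\label{Gam}
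\Gamma(q^{-3}Q;q)-\Gamma(q^3Q;q)=-3\log\zeta(Q;q).
\end{equation}
Let $J_0(\tau)$ be obtained from $J(\tau)$ by replacing $F^{\rm GW}$ with $\Gamma(e^{-3\tau/\hbar};q^\vee)$. By Proposition \ref{NS}, $\partial_\tau F^{\rm NS}=3i\log\zeta(-e^{-3\tau};q)$. Hence
\begin{equation}\label{J0}
J_0(t+i\pi)-J_0(t-i\pi)=iV(t).
\end{equation}
With $j$ running over $\frac12,\frac32,\dots$, put
\begin{equation}\label{Th}
\Theta(\tau)=e^{J_0(\tau)}\prod_{j}\bigl(1+e^{iV(\tau+2\pi ij)}\bigr)\bigl(1+e^{-iV(\tau-2\pi ij)}\bigr).
\end{equation}
Expand the product. Let $\Theta_n$ be the sum of the terms in which the number of factors $e^{iV}$ exceeds the number of factors $e^{-iV}$ by $n$. Then (\ref{J0}) gives $\Theta_n(\tau+2\pi i)=\Theta_{n+1}(\tau)$.

Let $y_j$, for $j\in\Z+\frac12$, be the quantities defined before Proposition \ref{GW}, taken at $(e^{-3\tau/\hbar},q^\vee)$. By (\ref{V2}), $e^{iV(\tau+2\pi ij)}$ is $y_j^3$ times a factor independent of $j$. This factor cancels in $\Theta_0$. So Proposition \ref{GW} gives $\Theta_0=e^{J}$, and
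$$\Theta(\tau)=\sum_ne^{J(\tau+2\pi in)}.$$
In particular $\Theta$ is a function of $\kappa$ for large $|\kappa|$. Since $\kappa=-\lambda(\tau\pm i\pi)$, Corollary \ref{cor} and Theorem \ref{main} show that $\Theta$ and $\Xi$ have the same zeros there, all simple.

Let ${\cal C}$ be the closed curve in the $\kappa$-plane given by $\tau\in[t_0-i\pi,t_0+i\pi]$. We compute $\frac1{2\pi i}\oint_{\cal C}g(-\kappa)\,d\log\Theta$. The infinite product yields the two vertical integrals in $\Sigma_{t_0}[gV']$. The factor $e^{J_0}$ yields $1/2\pi$ times
$$\frac1i\int_{t_0-i\pi}^{t_0+i\pi}g(\lambda(\tau+i\pi))J_0'(\tau)\,d\tau .$$
By (\ref{J0}), this is a primitive of $g(\lambda(t_0))V'(t_0)$. To find its constant term, note that
$$J_0'=\frac{9\tau^2}{4\pi h}+\frac\pi{2h}-\frac h{16\pi}+\frac1{2\pi}(\tau\partial_\tau+h\partial_h)\partial_\tau F^{\rm NS}+\partial_\tau\Gamma .$$
We must take the coefficient of $e^{0\cdot\tau}$ in the integrand, and integrate this polynomial over $[-i\pi,i\pi]$. The series $\Gamma$ and the term odd in $\tau$ contribute nothing. The first three terms integrate to $-3\sigma$. So the constant term is that of $g(\lambda(t))(-3\sigma+3ih\partial_h\log\zeta)$.

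By Theorem \ref{main}, $\oint_{\cal C}g(-\kappa)\,d\log(\Xi/\Theta)=0$ for all polynomials $g$. Hence $\log(\Xi/\Theta)$ extends to an entire function of $\kappa$. On the curves ${\cal C}$ with $e^{iV(t_0)}=1$, the inequality (\ref{den}) gives $|\Theta|\ge1/K$, while $\log|\Xi|\le K\log^3|\kappa|$. So this entire function is a constant $A(\hbar)$. This proves (\ref{TS}).

\medskip
{\bf All $\hbar$.} Let $\hbar$ range over a compact interval in $(0,\infty)$. Use the bound (\ref{betti}) below and the last property of $\Phi$ listed in the Introduction. They show that on a half-plane $\re t\ge K$, with $K$ independent of $\hbar$, the series (\ref{V}) is continuous in $(t,\hbar)$ and
$$|V(t)-9t^2/2h+3\sigma|\le K(1+|\im t|)e^{-\re t/K}.$$
So on a fixed half-plane the product in (\ref{Th}) and its expansion converge, locally uniformly in $(\tau,\hbar)$. For $|\im\tau|$ bounded, $\Theta_0e^{-J_0}$ is uniformly close to $1$ there.

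For generic $\hbar$ the small denominators do not affect radii of convergence. So $J_0$, and hence $J$, converge on a fixed half-plane. By analytic continuation $\Xi=e^A\Theta$ on it. Thus for generic $\hbar$ both theorems hold with uniform thresholds.

Next, each $\lambda_n$ is continuous in $\hbar$. Indeed, write $x_i=\sqrt\hbar\,x_i'$ with fixed operators $x_i'$. The forms are continuous in $\hbar$ on the common core ${\cal W}$, and are jointly lower semicontinuous. After adding $3$, each dominates the form for the smallest value of $\hbar$. The min-max principle then gives continuity, together with a uniform lower bound for $\lambda_n$. So $\Xi$ is continuous in $\hbar$ as well.

Theorem \ref{B} now follows for all $\hbar$, because generic values are dense. For real $\tau$ the product in (\ref{Th}) is positive. So $e^{A+J_0(\tau)}$, which is $\Xi$ divided by this product, extends continuously in $\hbar$. Therefore every $e^A\Theta_n(\tau)$ extends continuously, and their sum is $\Xi$. \qed

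\section{Algebraic geometry of local $\PP^2$}

In this section $q$ is an indeterminate and all series are formal.

\medskip
{\bf Sheaves.} The spaces $M_d$ have no odd cohomology, and $\Omega_d(1)=n_{0,d}$ \cite{B1,B2}. By the genus zero mirror theorem \cite{CKYZ}, the numbers $n_{0,d}$ grow at most exponentially. Hence
\begin{equation}\label{betti}
\sum_mB_{d,m}\le K^d .
\end{equation}

We recall the main theorem of Bousseau \cite{B1}. Consider the quantum torus with basis $e^{(r,d)}$ and product $e^{(r,d)}e^{(r',d')}=q^{3(dr'-rd')}e^{(r+r',d+d')}$. It is identified with the sign-twisted torus of \cite{B1} by the signs $(-1)^{r+d+rd}$. A ray of class $(r,d)$ has direction $(-r,d)$.

From each point $(n,-n^2/2)$, $n\in\Z$, of the parabola $y=-x^2/2$, draw the two tangent rays. Attach to them the functions $\Psi^q(e^{\pm(1,n)})$. Complete these rays to a consistent scattering diagram above the parabola. Far from the parabola, its vertical rays lie over the points $x=\chi/d-3/2$. Each pair $(d,\chi)$, with $d\ge1$ and $\chi\in\Z$, contributes the factor
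$$\exp\Bigl(-\sum_{k\ge1}\frac{\Omega_{d,\chi}(q^k)\,(-e^{(0,1)})^{dk}}{k(q^k-q^{-k})}\Bigr).$$
Here $\Omega_{d,\chi}$ is defined like $\Omega_d$, using the intersection cohomology of the moduli space of semistable sheaves with Euler characteristic $\chi$. By the theorem of Maulik and Shen \cite{MS}, $\Omega_{d,\chi}=\Omega_d$.

\begin{proposition}\label{NS}
$\displaystyle\log\zeta(Q;q)=-\sum_{d,k\ge1}\frac{d\,\Omega_d(q^k)\,(-Q)^{dk}}{k(q^k-q^{-k})}.$
\end{proposition}

\pf Let $\zeta_1(Q)$ be the exponential of the right side. A vertical strip of width one contains $d$ of the points $\chi/d-3/2$ for each $d$. So the product of its vertical rays is $\zeta_1(e^{(0,1)})$.

Let ${\cal U}$ be the ordered product of the rays met by the vertical half-line above the origin. At each order we shift this half-line slightly to make it generic. The classes in ${\cal U}$ satisfy $|r|\le d$. Indeed, $d-rx$ vanishes at the start of each initial ray, is additive at vertices, and grows at rate $|r|$ with the horizontal distance traveled. By balancing, a ray of rank $r$ arriving at $x=0$ has carried this rank across a whole unit interval.

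The diagram is periodic. So the corresponding product ${\cal U}'$ over $x=1$ is the image of ${\cal U}$ under $(r,d)\mapsto(r,d+r)$. Join the lower ends of the two half-lines by a path passing below the point $(\frac12,0)$. It crosses only two initial rays. Consistency gives
\begin{equation}\label{wall}
\Psi^q(e^{(-1,0)})\,\Psi^q(e^{(1,1)})={\cal U}\,\zeta_1(e^{(0,1)})\,{\cal U}'^{-1}
\end{equation}
in the completion along the cone spanned by $(-1,0)$ and $(1,1)$. The order of the factors is the one for which the class $(0,1)$ receives $\Omega_1=q^2+1+q^{-2}$.

Let this completed algebra act on $\C(q)[[X,Q/X]]$, with $e^{(-1,0)}=X$ and $e^{(0,1)}X^n=Qq^{-6n}X^n$. Let $D$ be the operator $X^n\mapsto D_nX^n$. Then $e^{(1,1)}=DX^{-1}D^{-1}$ and ${\cal U}'=D\,{\cal U}D^{-1}$. Put $c={\cal U}\cdot1$. Applying (\ref{wall}) to ${\cal U}'\cdot1$, we get $D_nb_n(c)=\zeta_1a_n(c)$. Since $c=1+O(Q)$, the pairing (\ref{pair}) with $u$ shows that $\zeta_1=\zeta$. \qed

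Substituting this formula into (\ref{V2}) gives (\ref{V}), since $B_{d,m}=0$ unless $m\equiv d+1\pmod 2$. The appearance of the quantum mirror map in this scattering diagram is studied in \cite{GRZZ}.

\medskip
{\bf Curves.} For a partition $\mu$ put $k(\mu)=\sum\mu_i(\mu_i-2i+1)$. Specialize the skew Schur functions at the power sums $p_k=1/(q^k-q^{-k})$, and put
$$Z(Q)=\sum_{\mu_1,\mu_2,\mu_3}\ \prod_{i\in\Z/3}Q^{|\mu_i|}q^{-3k(\mu_i)}\sum_\eta s_{\mu_i/\eta}\,s_{\mu_{i+1}/\eta}.$$
The topological vertex formula \cite{AKMV}, proved for local toric surfaces in \cite{Z,LLZ}, states that $\exp F^{\rm GW}(-Q,g_s)=Z(Q)$ for $q=e^{ig_s/2}$. We have written the two-leg vertex in terms of skew Schur functions, as in \cite{ORV}.

For $j\in\Z+\frac12$ put
$$y_j=\frac{Q^jq^{-3j^2}}{\zeta(q^{-6j}Q;q)},\qquad {\cal Z}(Q)=\sum_{{\cal A},{\cal B}}\ \prod_{j\in{\cal A}}y_j^3\prod_{j\in{\cal B}}y_j^{-3}.$$
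The sum is over finite sets ${\cal A}$ of positive and ${\cal B}$ of negative half-integers with $|{\cal A}|=|{\cal B}|$.

\begin{proposition}\label{GW}
With $\Gamma$ defined by (\ref{Gam}), one has $Z=e^\Gamma{\cal Z}$.
\end{proposition}

This is a resummed relative of the local/relative formula of \cite{BFGW} and of the compatibility relations of \cite{SWH,GG}. We give a direct proof.

\pf Consider the space with basis $X^j$, where $j\in\Z+\frac12$ and $|j|<N$. Let $G_\pm$ be the truncations to this space of multiplication by $1/\Psi^q(X^{\pm1})$. They are triangular and unipotent. Put $M=D^{-1}G_+G_-$.

We claim that the eigenvalues of $M$ are $y_j(1+O(Q^{N-|j|}))$. The characteristic polynomial is $\det(yG_-^{-1}-D^{-1}G_+)$. Substitute $y=Q^jy'$, and divide the $n$-th row by $Q^{\min(n,j)}$. Modulo $Q$, the determinant becomes a nonzero constant times $y'^k(y'-q^{-3j^2})$ for some $k\ge0$.

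By Lemma \ref{zeta}(i), at $y=y_j$ the rescaled matrix annihilates the truncation of $X^ju(X)|_{Q\mapsto q^{-6j}Q}$ up to order $Q^{N-|j|}$. The $j$-th entry of this vector is a unit. So the determinant vanishes to that order, and Hensel's lemma proves the claim.

We now compute the trace of $M^3$ on the $(N+n)$-th exterior power in two ways, for $n=0,1$. By the Jacobi--Trudi formula, the minors of $G_\pm$ are skew Schur functions at $p_k=(-1)^k/(q^k-q^{-k})$. The signs cancel in the trace. This gives the left side below, and the eigenvalues $\widetilde y_j$ of $M$ give the right side:
$$\bigl(Z(q^{-6n}Q)+o(1)\bigr)\prod_{-N<j<n}D_j^{-3}=\bigl({\cal Z}(q^{-6n}Q)+o(1)\bigr)\prod_{-N<j<n}\widetilde y_j^{\,3}.$$
Here $o(1)$ tends to zero $Q$-adically as $N\to\infty$.

Divide the identity for $n=1$ by the one for $n=0$, and let $N\to\infty$. We find that the substitution $Q\mapsto q^{-6}Q$ multiplies $Z/{\cal Z}$ by $\zeta(q^{-3}Q;q)^{-3}$. By (\ref{Gam}), it multiplies $e^\Gamma$ by the same factor. Both series have constant term $1$, so they are equal. \qed

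{\bf Example}. Put $[n]=(q^n-q^{-n})/(q-q^{-1})$. Then $\Omega_1=[3]$, $\Omega_2=-[6]$, $\Omega_3=[3][9]$, and ${\cal Z}=1+Q^3+\dots$. The two propositions give $n_{0,1}=3$, $n_{0,2}=-6$, $n_{0,3}=27$ and $n_{1,3}=-10$, which are the known values.

\begin{thebibliography}{HMMO}
\bibitem[ACDKV]{ACDKV} Aganagic M., Cheng M., Dijkgraaf R., Krefl D., Vafa C.: {\it Quantum geometry of refined topological strings}. JHEP 11 (2012) 019.
\bibitem[AKMV]{AKMV} Aganagic M., Klemm A., Mari\~no M., Vafa C.: {\it The topological vertex}. Comm. Math. Phys. 254 (2005).
\bibitem[B1]{B1} Bousseau P.: {\it Scattering diagrams, stability conditions, and curve counting on $\PP^2$}. J. Algebraic Geom. 31 (2022).
\bibitem[B2]{B2} Bousseau P.: {\it A proof of N. Takahashi's conjecture for $(\PP^2,E)$ and a refined sheaves/Gromov--Witten correspondence}. Duke Math. J. 172 (2023).
\bibitem[BFGW]{BFGW} Bousseau P., Fan H., Guo S., Wu L.: {\it Holomorphic anomaly equation for $(\PP^2,E)$ and the Nekrasov--Shatashvili limit of local $\PP^2$}. Forum Math. Pi 9 (2021).
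\bibitem[CKYZ]{CKYZ} Chiang T.-M., Klemm A., Yau S.-T., Zaslow E.: {\it Local mirror symmetry: calculations and interpretations}. Adv. Theor. Math. Phys. 3 (1999).
\bibitem[CKK]{CKK} Choi J., Katz S., Klemm A.: {\it The refined BPS index from stable pair invariants}. Comm. Math. Phys. 328 (2014).
\bibitem[DKS]{DKS} Doran C., Kerr M., Sinha Babu S.: {\it $K_2$ and quantum curves}. Preprint, 2021.
\bibitem[F]{F} Faddeev L.D.: {\it Discrete Heisenberg--Weyl group and modular group}. Lett. Math. Phys. 34 (1995).
\bibitem[G]{G} Goncharov A.B.: {\it Pentagon relation for the quantum dilogarithm and quantized ${\cal M}^{\rm cyc}_{0,5}$}. arXiv:0706.4054.
\bibitem[GRZZ]{GRZZ} Gr\"afnitz T., Ruddat H., Zaslow E., Zhou B.: {\it Enumerative geometry of quantum periods}. Preprint, 2025.
\bibitem[GG]{GG} Grassi A., Gu J.: {\it BPS relations from spectral problems and blowup equations}. Lett. Math. Phys. 109 (2019).
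\bibitem[GHM]{GHM} Grassi A., Hatsuda Y., Mari\~no M.: {\it Topological strings from quantum mechanics}. Ann. Henri Poincar\'e 17 (2016).
\bibitem[H]{H} Hatsuda Y.: {\it Comments on exact quantization conditions and non-perturbative topological strings}. Preprint, 2015.
\bibitem[HMMO]{HMMO} Hatsuda Y., Mari\~no M., Moriyama S., Okuyama K.: {\it Non-perturbative effects and the refined topological string}. JHEP 09 (2014) 168.
\bibitem[KMZ]{KMZ} Kashaev R., Mari\~no M.: {\it Operators from mirror curves and the quantum dilogarithm}. Comm. Math. Phys. 346 (2016). See also Kashaev R., Mari\~no M., Zakany S.: {\it Matrix models from operators and topological strings, 2}. Ann. Henri Poincar\'e 17 (2016).
\bibitem[KS]{KS} Kashaev R., Sergeev S.: {\it On the spectrum of the local $\PP^2$ mirror curve}. Ann. Henri Poincar\'e 21 (2020).
\bibitem[LST]{LST} Laptev A., Schimmer L., Takhtajan L.: {\it Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves}. Geom. Funct. Anal. 26 (2016).
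\bibitem[LLZ]{LLZ} Liu C.-C.M., Liu K., Zhou J.: {\it A formula of two-partition Hodge integrals}. J. Amer. Math. Soc. 20 (2007).
\bibitem[MS]{MS} Maulik D., Shen J.: {\it Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles}. Geom. Topol. 27 (2023).
\bibitem[ORV]{ORV} Okounkov A., Reshetikhin N., Vafa C.: {\it Quantum Calabi--Yau and classical crystals}. In: The unity of mathematics, Birkh\"auser, 2006.
\bibitem[SWH]{SWH} Sun K., Wang X., Huang M.-x.: {\it Exact quantization conditions, toric Calabi--Yau and non-perturbative topological string}. JHEP 01 (2017) 061.
\bibitem[WZH]{WZH} Wang X., Zhang G., Huang M.-x.: {\it New exact quantization condition for toric Calabi--Yau geometries}. Phys. Rev. Lett. 115 (2015).
\bibitem[Z]{Z} Zhou J.: {\it Localizations on moduli spaces and free field realizations of Feynman rules}. arXiv:math/0310283.
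\end{thebibliography}
\end{document}
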